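\documentclass[a4paper,12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\title{\textsc{A Sharp Bound on Graviton Masses in Kaluza-Klein Theory}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Kaluza-Klein graviton masses obey $m_n\le n\,m_1$ at every level $n$, for any compact internal space of non-negative Ricci or Bakry-\'Emery curvature, closed or with convex boundary. The bound is attained in every dimension, and equality at a single level $n\ge2$ forces a flat extra dimension. This also proves the conjecture $\mu_n\le n^2\mu_1$ for the Neumann eigenvalues of convex domains.
\end{abstract}

\section{Introduction}
In the theory of Kaluza [1] and Klein [2], a circle of radius $R$ turns the five dimensional graviton into a tower of four dimensional spin-2 fields with masses $|n|/R$. A detailed account is given by Satheesh Kumar and Suresh [3]. In that theory the lightest mass fixes the whole tower. Modern compactifications use curved spaces of higher dimension, whose spectra can seldom be computed, and it is natural to ask how much of this rule survives.

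Consider the $D$ dimensional line element
\begin{equation}\label{metric}
d\hat s^2=e^{2\omega(y)}\left(ds_4^2+ds_Y^2\right),
\end{equation}
where $ds_4^2$ is maximally symmetric, $Y$ is a smooth, compact, connected Riemannian manifold and $\omega$ is a smooth function on $Y$. The graviton masses are given by [4]
\begin{equation}\label{mass}
-L\Psi=m^2\Psi,\qquad L=\Delta-\nabla W\cdot\nabla,\qquad W=-(D-2)\omega,
\end{equation}
with the Neumann condition if $Y$ has a boundary. We list them with multiplicity as $0=m_0<m_1\le m_2\le\dots$. Some assumption on $Y$ is needed, since in three or more internal dimensions any finite part of the spectrum can be prescribed [5]. We assume
\begin{equation}\label{curv}
\mathrm{Ric}_W\equiv\mathrm{Ric}+\nabla^2W\ge0\ \text{ on }Y,\qquad \mathrm{II}\ge0\ \text{ on }\partial Y,
\end{equation}
where $\mathrm{Ric}_W$ is the Bakry-\'Emery tensor and $\mathrm{II}$ is the second fundamental form of the boundary, which may be empty. This covers the unwarped compactifications on tori, on Calabi-Yau and $G_2$ manifolds, and on the Einstein spaces of Freund-Rubin vacua.

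For closed $Y$ obeying (\ref{curv}), Funano and Shioya [6] bounded $m_n/m_1$ independently of the dimension, and Liu [7] proved $m_n^2\le641\,n^2m_1^2$. De Luca, De Ponti, Mondino and Tomasiello [8] obtained the constant $2816/5$, in a setting which also allows brane singularities and some negative curvature. Sharp constants in general dimension have been known only at the lowest levels. Bonifacio and Hinterbichler [9] proved $m_{n+1}\le2m_n$ on closed Ricci-flat manifolds with non-negative Lichnerowicz operator, which is sharp for $m_2$ but iterates only to $m_n\le2^{n-1}m_1$. For the Neumann eigenvalues $\mu_n=m_n^2$ of a convex Euclidean domain, $\mu_n\le n^2\mu_1$ is conjectured in [10]. Tang and Zhang [11] recently proved the cases $n=2,3$ of that conjecture and left $n\ge4$ open.

We settle the question at all levels.

\medskip
\noindent\textbf{Theorem.} \textit{If (\ref{curv}) holds, then}
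\begin{equation}\label{main}
m_n\le n\,m_1\qquad\textit{for every } n\ge1 .
\end{equation}
\textit{If equality holds for one $n\ge2$, then $m_k=k\,m_1$ for all $k\le n$, and every integer multiple of $m_1$ is a graviton mass. Moreover, an open dense subset of $Y$ is then a Riemannian product $(0,\pi/m_1)\times Y'$, with $W$ constant along the first factor.}
\medskip

Three ideas are taken from earlier work. Tang and Zhang [11] build trial functions from the first eigenfunction $u$ and control them by weighted Bochner identities. The comparison of $|\nabla u|$ with $u$ underlies the gradient estimates of Li and Yau and of Zhong and Yang [12]. Ashbaugh and Benguria [13] bound eigenvalue ratios in one dimension by a Pr\"ufer phase and the inequality $|\sin n\theta|\le n|\sin\theta|$. The trial functions of [11] are polynomials in $u$. Ours have the form $|\nabla u|^{n^2/2}f(u/|\nabla u|)$, and the new steps are a closed system of ordinary differential equations which governs them and a comparison phase for that system.

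Section 2 derives the system. Section 3 constructs the comparison phase and proves the theorem. It also treats a single warped extra dimension, where the null energy condition can replace (\ref{curv}).

\section{The Lightest Graviton as a Fifth Dimension}
We choose units in which $m_1=1$ and take a real $u\ne0$ with $Lu=-u$. We fix a level $n\ge2$ and set
\begin{equation}
\lambda=n^2,\qquad N=\lambda-1,\qquad p=\lambda/2 .
\end{equation}
Integrals over $Y$ and $\partial Y$ carry the weight $e^{-W}$, and $\mathrm{div}X=e^{W}\nabla\cdot(e^{-W}X)$. By the min-max principle, $m_n^2\le\lambda+\epsilon$ if the form
\begin{equation}
Q(F)=\int_Y\left(|\nabla F|^2-\lambda F^2\right)
\end{equation}
is at most $\epsilon\int_YF^2$ on an $(n+1)$ dimensional space of Lipschitz functions. To find such a space we use $u$ to define a single coordinate $s$, and integrate out all the other directions.

\subsection{Bochner Identity}
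Let $v=|\nabla u|$. On the open set $U=\{v>0\}$ we define
\begin{equation}
s=\frac uv,\qquad e=\frac{\nabla u}{v},\qquad \zeta=\frac{\nabla v}{v}.
\end{equation}
The Bochner identity reads $\frac12Lv^2=|\nabla^2u|^2-v^2+\mathrm{Ric}_W(\nabla u,\nabla u)$. Together with $Lu=-u$ it gives
\begin{equation}\label{local}
\nabla s=e-s\zeta,\qquad \mathrm{div}\,e=-s-e\cdot\zeta,\qquad \mathrm{div}\,\zeta=\eta-1-|\zeta|^2,
\end{equation}
where
\begin{equation}\label{eta}
\eta=\frac{|\nabla^2u|^2-|\nabla v|^2}{v^2}+\mathrm{Ric}_W(e,e)\ge0 .
\end{equation}
The sign follows from $\nabla v=(\nabla^2u)e$ and (\ref{curv}). On the boundary, with outward normal $\nu$, the Neumann condition and its tangential derivative give
\begin{equation}\label{bdry}
e\cdot\nu=0,\qquad \zeta\cdot\nu=-\mathrm{II}(e,e)\le0 .
\end{equation}

\subsection{Reduced Equations}
We define measures $A_0,A_1,A_2,H$ on the $s$ axis by
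\begin{align}
\int\chi\,(dA_0,\,dA_1,\,dA_2)&=\int_U\chi(s)\,v^\lambda\,\left(1,\ e\cdot\zeta,\ |\zeta|^2\right),\\
\int\chi\,dH&=\int_U\chi(s)\,v^\lambda\eta+\int_{U\cap\partial Y}\chi(s)\,v^\lambda\,\mathrm{II}(e,e).
\end{align}
They are finite, because $\zeta=O(v^{-1})$, $\eta=O(v^{-2})$ and $\lambda\ge4$. All except $A_1$ are non-negative.

Let $\chi$ be smooth with compact support. The vector fields $\chi(s)v^\lambda e$ and $\chi(s)v^\lambda\zeta$ are $O(v^{\lambda-1})$ and their derivatives are $O(v^{\lambda-2})$, so they extend by zero to $C^1$ fields on $Y$. The divergence theorem, with (\ref{local}) and (\ref{bdry}), gives
\begin{align}
\int\chi'\,(dA_0-s\,dA_1)+\int\chi\,(N\,dA_1-s\,dA_0)&=0,\\
\int\chi'\,(dA_1-s\,dA_2)+\int\chi\,(dH-dA_0+N\,dA_2)&=0 .
\end{align}
A distribution whose derivative is a measure is a function of locally bounded variation. Hence there are two such functions $B(s)$ and $Z(s)$ with
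\begin{align}
B\,ds&=dA_0-s\,dA_1, & dB&=N\,dA_1-s\,dA_0,\label{B}\\
Z\,ds&=dA_1-s\,dA_2, & dZ&=dH-dA_0+N\,dA_2.\label{Z}
\end{align}
We also put $C=B-sZ$. Since $\nabla s=e-s\zeta$, these functions satisfy
\begin{equation}\label{meaning}
\int\chi\,(B,\,Z,\,C)\,ds=\int_U\chi(s)\,v^\lambda\left(e\cdot\nabla s,\ \zeta\cdot\nabla s,\ |\nabla s|^2\right)
\end{equation}
for every bounded Borel function $\chi$ of compact support. In particular $C\ge0$. From (\ref{B}) and (\ref{Z}) we get
\begin{equation}\label{C}
dC=(N-1)Z\,ds-s\,dH .
\end{equation}

\subsection{Positivity}
We shall divide by $B$ and $C$, so we show that both have positive lower bounds on bounded intervals. Replacing $u$ by $-u$ replaces $B(s),C(s)$ by $B(-s),C(-s)$, so it is enough to consider $s>0$.

\subsubsection{The Function $B$}
On $\{u>0\}$ we have $\mathrm{div}(u^N\nabla u)=u^{\lambda-2}(Nv^2-u^2)$, and the integral of this over $\{u>0\}$ vanishes. We also have $u^N\nabla u\cdot\nabla s=s^Nv^\lambda\,e\cdot\nabla s$. Apply the divergence theorem to $\chi(s)u^N\nabla u$, where $\chi$ is a smooth step from $0$ to $1$ near $s=\sigma>0$, and $\chi=1$ at the points with $v=0<u$. Letting the step become sharp, we find for all but countably many $\sigma$
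\begin{equation}\label{flux}
\sigma^NB(\sigma)=\int_{\{u>\sigma v\}}u^{\lambda-2}(u^2-Nv^2)=\int_0^\sigma s^{\lambda-2}(N-s^2)\,dA_0 .
\end{equation}

For $\sigma\ge\sqrt N$ the middle expression is non-increasing in $\sigma$. It is positive, since the region contains a neighbourhood of a maximum point of $u$, where $v=0$.

For $\sigma\le\sqrt N$ we use the last expression. The function $u$ changes sign, so some small ball in $\{u>0\}$ touches $\{u=0\}$ at an interior point of $Y$. Hopf's lemma gives $v>0$ there, and hence $\nabla s=e\ne0$. Thus $dA_0\ge c\,ds$ near $s=0$ for some $c>0$. The last expression in (\ref{flux}) is therefore at least a positive constant times $\sigma^N$ on $(0,\sqrt N]$. This proves the claim for $B$.

\subsubsection{The Function $C$}
It suffices to show that all one-sided limits of $C$ are positive. At the origin $C(0+)=B(0+)>0$. At $s_0>0$, equation (\ref{C}) gives $C(s_0-)\ge C(s_0+)$. If $C(s_0+)=0$, it also gives $C(s)\le c\,(s-s_0)$ on $(s_0,s_0+1)$. But (\ref{meaning}) and the Cauchy-Schwarz inequality imply
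\begin{equation}
\left(\int\chi B\,ds\right)^2\le A_0(\mathbb R)\int\chi^2C\,ds .
\end{equation}
Taking $\chi=(s-s_0)^{-1}$ on $(s_0+\epsilon,s_0+1)$ and zero elsewhere, we would get $(\log\epsilon)^2\le c'|\log\epsilon|$ for all small $\epsilon$. This is false, so $C(s_0+)>0$.

\subsection{Change of Parameter}
The measures may have singular parts and atoms. These are removed by a standard change of parameter. Put $d\Lambda=ds+dA_0+dA_2+dH$, and let $s(t)$, $t\in\mathbb R$, be the generalized inverse of a distribution function of $\Lambda$. It is non-decreasing, Lipschitz and onto, and it carries $dt$ to $d\Lambda$. Each atom of $\Lambda$ becomes an interval on which $s(t)$ is constant.

Let $a_0,a_1,a_2,h$ be the densities of $A_0,A_1,A_2,H$ with respect to $\Lambda$, evaluated at $s(t)$. They are bounded, with $a_0,a_2,h\ge0$ and $a_1^2\le a_0a_2$. The corresponding density of $ds$ is $\dot s=ds/dt$.

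We regard $B,Z,C$ as functions of $t$, interpolating linearly between their one-sided limits on the intervals where $s$ is constant. They become locally Lipschitz, and $B$ and $C$ remain positive. For almost every $t$, equations (\ref{B}) and (\ref{Z}) now read
\begin{equation}\label{dens}
\begin{aligned}
B\dot s&=a_0-sa_1, &\qquad \dot B&=Na_1-sa_0,\\
Z\dot s&=a_1-sa_2, & \dot Z&=h-a_0+Na_2 .
\end{aligned}
\end{equation}
Next we set
\begin{equation}
z=\frac ZB,\qquad w=s+z,\qquad \xi=\frac CB=1-sz=1+s^2-sw>0,
\end{equation}
\begin{equation}
\kappa=N-s^2,\qquad \rho=\frac{\dot s}{\xi}\ge0,\qquad \delta=a_2-Bz^2\rho .
\end{equation}
The left column of (\ref{dens}) gives
\begin{equation}\label{split}
a_2=Bz^2\rho+\delta,\qquad a_1=Bz\rho+s\delta,\qquad a_0=B\rho+s^2\delta .
\end{equation}
Hence $a_0a_2-a_1^2=B\xi^2\rho\,\delta$, so that $\delta\ge0$ where $\rho>0$. Where $\rho=0$ we have $\delta=a_2\ge0$ as well. The right column of (\ref{dens}) becomes
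\begin{equation}\label{Bdot}
\dot B=B\rho\,(Nz-s)+s\kappa\delta,\qquad \dot Z=h+B\rho\,(Nz^2-1)+\kappa\delta .
\end{equation}
Therefore $B\dot z=\dot Z-z\dot B=h-B\xi\rho+\kappa\xi\delta$, and we arrive at
\begin{equation}\label{motion}
\dot s=\xi\rho,\qquad \dot w=\frac{h+\kappa\xi\delta}{B},\qquad \rho,\ h,\ \delta\ge0 .
\end{equation}

\subsection{Remarks on the Reduction}
The internal space has been replaced by a curve $(s(t),w(t))$ in the plane region $\xi>0$. Its meaning is clearest when $Y$ is an interval with coordinate $y$ and $u',s'>0$ in the interior. In that case $w=W'(y)$.
\begin{itemize}
\item The rate $\rho$ measures length. On the interval $\rho\,dt=dy$.
\item The rate $h$ measures curvature. On the interval $h=B\rho\,W''$.
\item The rate $\delta$ measures the spread of $\zeta$ over a level set of $s$, and vanishes on the interval. Its effect on $w$ has no fixed sign, and this is the difficulty created by the other dimensions.
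\end{itemize}

\section{Comparison with Klein's Tower}
On a flat interval of length $\pi$ we have $u=-\cos\theta$ and $s=-\cot\theta$, and the mode $\cos n\theta$ has $n$ nodes. We now show that a trial mode of mass $n$ oscillates at least as much along any curve obeying (\ref{motion}).

\subsection{Trial Modes}
For $F=v^pf(s)$ with $f$ Lipschitz, we have $\nabla F=v^p(pf\zeta+f'\nabla s)$ almost everywhere on $U$. By (\ref{meaning}) and (\ref{split}), the contribution of a bounded range of $s$ to $Q(F)$ is the integral over $t$ of
\begin{multline}\label{integrand}
p^2f^2a_2+2pff'Z\dot s+f'^2C\dot s-\lambda f^2a_0\\
=B\rho\left[(\xi f'+pzf)^2-\lambda f^2\right]+\delta\,(p^2-\lambda s^2)f^2 .
\end{multline}
We choose $f$ by taking a non-zero solution $(f,j)$ of the linear system
\begin{equation}\label{system}
\dot f=\rho\,(j-pzf),\qquad \frac{d}{dt}(Bj)=B\rho\,(pzj-\lambda f)+\delta\,(p^2-\lambda s^2)f,
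\end{equation}
whose coefficients are locally bounded. Locally $|\dot f|\le c\,\dot s$, so $f$ is indeed a Lipschitz function of $s$, and $j=\xi f'+pzf$ where $\rho>0$. The expression (\ref{integrand}) is then the total derivative
\begin{equation}\label{total}
\frac{d}{dt}(Bjf).
\end{equation}

We define the phase $\alpha(t)$ as a continuous angle for which $(j,\lambda f)$ is a positive multiple of $(\sin\alpha,-\cos\alpha)$. From (\ref{Bdot}) and (\ref{system}),
\begin{equation}
\frac{dj}{dt}=\rho\left[(p-N)zj+sj-\lambda f\right]+\frac\delta B\left[(p^2-\lambda s^2)f-s\kappa j\right].
\end{equation}
Using $2p-N=1$ and $p^2=\lambda^2/4$, we obtain
\begin{equation}\label{alpha}
\dot\alpha=P_t(\sin\alpha,-\cos\alpha),
\end{equation}
where $P_t$ is the quadratic form
\begin{equation}
P_t(\phi,\psi)=\rho\left(\lambda\phi^2-w\phi\psi+\psi^2\right)+\frac\delta B\left[\left(s^2-\frac\lambda4\right)\psi^2+s\kappa\phi\psi\right].
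\end{equation}

\subsection{Comparison Phase}
For the moment we treat $s$ and $w$ as independent variables, and denote partial derivatives by subscripts. For each $s$, the condition $\xi=1+s^2-sw>0$ defines an interval of $w$ containing $0$. On it we solve
\begin{equation}\label{barrier}
\phi_w=\frac{\psi}{2\xi},\qquad \psi_w=-\frac{\kappa\phi}{2\xi},
\end{equation}
with the initial values of the flat mode,
\begin{equation}\label{init}
\phi(s,0)=\sin n\theta,\qquad \psi(s,0)=-n\cos n\theta,\qquad s=-\cot\theta,\quad 0<\theta<\pi .
\end{equation}
The vector $(\phi,\psi)$ is smooth and never zero. We write it as a positive multiple of $(\sin\beta,-\cos\beta)$, with $\beta(s,w)$ continuous and $\beta(s,0)\to0$ as $s\to-\infty$. Then $\beta(s,0)$ and $n\theta$ pass through the multiples of $\pi/2$ together.

\subsubsection{Two Positive Quantities}
By (\ref{barrier}), $E=\psi^2+\kappa\phi^2$ is independent of $w$. Since $\kappa=n^2-1/\sin^2\theta$, its value is
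\begin{equation}\label{E}
E=n^2-\frac{\sin^2n\theta}{\sin^2\theta}>0 .
\end{equation}
The second quantity is $\Sigma=K/\xi-\Omega$, where
\begin{equation}
\begin{aligned}
K&=\lambda\phi^2-w\phi\psi+\psi^2=E+(1+s^2)\phi^2-w\phi\psi,\\
\Omega&=\phi\psi_s-\psi\phi_s .
\end{aligned}
\end{equation}
We differentiate using (\ref{barrier}), $\xi_w=-s$, $\xi_s=2s-w$ and $\kappa_s=-2s$. This gives
\begin{align}
\xi K_w&=sw\phi\psi-\frac w2\left(\psi^2-\kappa\phi^2\right),\\
\xi^2(K/\xi)_w&=\xi K_w+sK=\left(s-\frac w2\right)E+\left[s(1+s^2)+w\kappa\right]\phi^2,\\
\xi^2\Omega_w&=-\xi^2\left[\left(\frac{\kappa}{2\xi}\right)_{\!s}\phi^2+\left(\frac1{2\xi}\right)_{\!s}\psi^2\right]=\left(s-\frac w2\right)E+s\xi\phi^2 .
\end{align}
Subtracting the last two lines, we get $\xi^2\Sigma_w=w(s^2+\kappa)\phi^2=Nw\phi^2$. At $w=0$ we have $K=n^2$ and $\Omega=n^2/(1+s^2)$, so $\Sigma=0$ there. Hence
\begin{equation}\label{Sigma}
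\Sigma(s,w)=N\int_0^w\frac{x\,\phi(s,x)^2}{\xi(s,x)^2}\,dx\ge0
\end{equation}
for both signs of $w$. The inequality is strict for $w\ne0$, because the zeros of $\phi(s,\cdot)$ are simple.

\subsubsection{Phase Inequality}
Now we evaluate $\phi,\psi,\beta$ on the curve $(s(t),w(t))$. By (\ref{motion}) and (\ref{barrier}),
\begin{equation}
(\phi^2+\psi^2)\dot\beta=\phi\dot\psi-\psi\dot\phi=\rho\,\xi\Omega-\frac{E}{2\xi}\,\frac{h+\kappa\xi\delta}{B}.
\end{equation}
Define $G(t)=P_t(\sin\beta,-\cos\beta)-\dot\beta$. In $(\phi^2+\psi^2)G$ the coefficient of $\delta/B$ is
\begin{equation}
\left(s^2-\frac\lambda4\right)\psi^2+s\kappa\phi\psi+\frac\kappa2\left(\psi^2+\kappa\phi^2\right).
\end{equation}
Completing the square and using $s^2+\kappa=\lambda-1$, we find
\begin{equation}\label{key}
(\phi^2+\psi^2)\,G=\rho\,\xi\Sigma+\frac{hE}{2\xi B}+\frac\delta B\left[\frac12(\kappa\phi+s\psi)^2+\frac{\lambda-2}{4}\,\psi^2\right].
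\end{equation}
Every term on the right is non-negative. The exponent $p=n^2/2$ was chosen to make the last one so. From (\ref{alpha}),
\begin{equation}\label{compare}
\frac{d}{dt}(\alpha-\beta)=c(t)(\alpha-\beta)+G,\qquad G\ge0,
\end{equation}
with $c(t)$ locally bounded. Thus if $\alpha\ge\beta$ at some $t$, the same holds at all later $t$.

\subsection{Graviton Spectrum}
\subsubsection{The Mass Bound}
Choose $S>\sqrt N$ such that $\pm S$ are not atoms of $\Lambda$, and define $t_\pm$ by $s(t_\pm)=\pm S$. On the lines $s=\pm S$, equation (\ref{E}) says $\psi^2>(S^2-N)\phi^2$. So for every allowed $w$,
\begin{equation}\label{tan}
\cos\beta\ne0,\qquad |\tan\beta|<(S^2-N)^{-1/2}.
\end{equation}
On these lines $\sin\theta<1/n$, so $\theta$ is within $\pi/2n$ of $0$ when $s=-S$, and of $\pi$ when $s=S$. This locates $\beta$ at $w=0$, and continuity in $w$ then gives
\begin{equation}\label{ends}
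|\beta(t_-)|<\frac\pi2,\qquad |\beta(t_+)-n\pi|<\frac\pi2 .
\end{equation}

We solve (\ref{system}) with $\alpha(t_-)=\beta(t_-)$. By (\ref{compare}), $\alpha(t_+)\ge\beta(t_+)>(n-\frac12)\pi$. Let $t_1<\dots<t_n$ be the first values of $t>t_-$ at which $\alpha$ reaches $\frac12\pi,\dots,(n-\frac12)\pi$. At each of them $f=0$. Put $t_0=t_-$. Let $t_{n+1}$ be the first value at which $\alpha$ reaches $(n+\frac12)\pi$ if this happens by $t_+$, and let $t_{n+1}=t_+$ otherwise.

For $i=0,\dots,n$, let $f_i$ equal $f$ on $[s(t_i),s(t_{i+1})]$ and zero on the rest of $[-S,S]$. Each $f_i$ is Lipschitz. None vanishes identically, since $\cos\alpha\ne0$ somewhere in each $[t_i,t_{i+1}]$. We define
\begin{equation}
F_i=\begin{cases}
v^pf_i(u/v) & \text{where } |u|\le Sv,\ v>0,\\[2pt]
f_i(\pm S)\,(|u|/S)^p & \text{on } T_\pm=\{\pm u>Sv\},\\[2pt]
0 & \text{where } u=v=0 .
\end{cases}
\end{equation}
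As a function of $(u,v)$ this is homogeneous of degree $p\ge2$ and Lipschitz on the unit semicircle, so $F_i$ is Lipschitz on $Y$. It is non-zero in $L^2$, because $C>0$ and (\ref{meaning}) show that every interval of $s$ has a preimage of positive volume. The sets $\{F_i\ne0\}$ are disjoint, so the $F_i$ are orthogonal both in $L^2$ and for $Q$.

By (\ref{total}), $Q(F_i)=0$ whenever $f$ vanishes at both $t_i$ and $t_{i+1}$. It remains to estimate $F_0$, and also $F_n$ in the case $\alpha(t_+)<(n+\frac12)\pi$. The boundary term at $t_\pm$ is
\begin{equation}
\pm Bjf=\mp\lambda Bf^2\tan\alpha\le\mp\lambda Bf^2\tan\beta\le\frac{\lambda Bf^2}{\sqrt{S^2-N}} .
\end{equation}
Here we used $\alpha=\beta$ at $t_-$, the ordering $(n-\frac12)\pi<\beta\le\alpha<(n+\frac12)\pi$ at $t_+$, and (\ref{tan}). Equation (\ref{flux}) and its mirror image give $S^NB(\pm S)\le\int_{T_\pm}|u|^\lambda$, that is,
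\begin{equation}
Bf^2\big|_{t_\pm}\le S\int_{T_\pm}F_i^2
\end{equation}
for the piece in question. On $T_\pm$ we have $|\nabla F_i|\le(p/S)|F_i|$. Adding the contribution of $T_\pm$ to the boundary term, we obtain for every $i$
\begin{equation}\label{final}
Q(F_i)\le\epsilon_S\int_YF_i^2,\qquad \epsilon_S=\frac{p^2}{S^2}+\lambda\left(\frac{S}{\sqrt{S^2-N}}-1\right).
\end{equation}
By orthogonality the same bound holds on the span of $F_0,\dots,F_n$. Hence $m_n^2\le n^2+\epsilon_S$, and letting $S\to\infty$ proves (\ref{main}).

\subsubsection{The Case of Equality}
Suppose $m_n=n$. We first show that $G=0$ almost everywhere. If not, $G>0$ on a set of positive measure in some interval $I=\{t:|s(t)|\le S_0\}$, where $\pm S_0$ are not atoms. By (\ref{compare}), the solution of (\ref{alpha}) which equals $\beta$ at the start of $I$ exceeds $\beta$ at its end. By continuity this remains true if, for $t\in I$, we add $\gamma a_0f$ to the right side of the second equation in (\ref{system}), with $\gamma>0$ small enough.

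Fix this $\gamma$ and repeat the construction above with the modified system, for any large $S$. Solutions of a scalar Lipschitz equation cannot cross, so we still have $\alpha(t_+)\ge\beta(t_+)$. The total derivative (\ref{total}) now contains the extra term $\gamma a_0f^2$. We obtain an $(n+1)$ dimensional space on which
\begin{equation}
Q(F)+\gamma\int_{\{|u|<S_0v\}}F^2\le\epsilon_S\int_YF^2 .
\end{equation}
In it choose a normalized $F$ orthogonal to the modes of levels $0,\dots,n-1$. Then $Q(F)\ge0$, so both terms on the left tend to zero as $S\to\infty$. Since the spectrum is discrete, a subsequence converges in $L^2$ to a normalized eigenfunction of eigenvalue $\lambda$. This eigenfunction vanishes on the non-empty open set $\{|u|<S_0v\}$, which contradicts unique continuation [14].

So all three terms in (\ref{key}) vanish. The square bracket there is strictly positive, since $\psi=0$ implies $\kappa\phi^2=E>0$. Hence $h=\delta=0$, and (\ref{Sigma}) gives $\rho w=0$. By (\ref{split}),
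\begin{equation}
a_2+2sa_1+s^2a_0=B\rho w^2=0,
\end{equation}
which means that $\zeta+se=0$ on $U$. Thus $\nabla(u^2+v^2)=0$ on $U$, and this gradient also vanishes wherever $\nabla u=0$. After rescaling $u$ we may write
\begin{equation}
u=-\cos\vartheta,\qquad v=\sin\vartheta,\qquad \nabla\vartheta=e\quad\text{on } U=\{0<\vartheta<\pi\}.
\end{equation}
The set $U$ is dense, since $Lu=-u$ prevents $u=\pm1$ on an open set.

From $h=0$ we have $\eta=0$. With $(\nabla^2u)e=\nabla v=-ue$, equation (\ref{eta}) then gives $\nabla^2u=-u\,e\otimes e$, that is, $\nabla^2\vartheta=0$. Now $Lu=-u$ gives $e\cdot\nabla W=0$. The parallel unit field $e$ is tangent to the boundary, and its flow identifies $U$ isometrically with $(0,\pi)\times\{u=0\}$.

Finally, $\cos k\vartheta$ is a polynomial in $u$. It is therefore smooth and obeys the Neumann condition, and it satisfies $L\cos k\vartheta=-k^2\cos k\vartheta$. So every integer $k\ge0$ is a mass. If $m_n=n$, the masses $0,1,\dots,n-1$ exhaust those below $n$, and $m_k=k$ for $k\le n$. This completes the proof of the theorem.

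For closed $Y$ and constant $W$, the spaces having a first eigenfunction with $u^2+v^2$ constant have been classified by Lai and Sun [15], in their study of Buser's inequality.

\subsubsection{A Warped Fifth Dimension}
Condition (\ref{curv}) fails in the Randall-Sundrum model [16], but in five dimensions the null energy condition is enough. Take $ds_4^2$ flat and $Y=[0,\ell]$ in (\ref{metric}), with the Neumann problem (\ref{mass}). The null energy condition in the bulk is $\omega'^2-\omega''\ge0$.

The substitution $\Phi=e^{-W/2}\Psi'$, with inverse $\Psi=-m^{-2}e^W(e^{-W/2}\Phi)'$, identifies the massive modes with the Dirichlet modes of
\begin{equation}
-\Phi''+V\Phi=m^2\Phi,\qquad V=\frac{W'^2}{4}+\frac{W''}{2}=\frac94\omega'^2-\frac32\omega''\ge\frac34\omega'^2 .
\end{equation}
For $V\ge0$, Ashbaugh and Benguria [13] proved $m_n\le n\,m_1$. A small variation of their argument gives more. The Pr\"ufer phase $\Theta_m$, defined by $\Phi'/\Phi=m\cot\Theta_m$, obeys
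\begin{equation}
\Theta_m'=m-\frac Vm\sin^2\Theta_m,\qquad \Theta_m(0)=0 .
\end{equation}
By Sturm's oscillation theorem, $\Theta_m(\ell)-n\pi$ has the sign of $m-m_n$. For $k,l\ge1$ put $a=\Theta_{m_k}$, $b=\Theta_{m_l}$ and $M=m_k+m_l$. Then
\begin{equation}\label{cs}
\frac{\sin^2(a+b)}{M}\le\frac{(|\sin a|+|\sin b|)^2}{M}\le\frac{\sin^2a}{m_k}+\frac{\sin^2b}{m_l},
\end{equation}
so that $(a+b)'\le M-(V/M)\sin^2(a+b)$. It follows that $\Theta_M(\ell)\ge(k+l)\pi$, or
\begin{equation}\label{sub}
m_{k+l}\le m_k+m_l .
\end{equation}
The first inequality in (\ref{cs}) is strict except at the finitely many zeros of $\sin a\sin b$. Equality in (\ref{sub}) therefore requires $V=0$, and hence a constant warp factor. In particular, a graviton of level $n$ in these models has no phase space to decay into two massive gravitons whose levels add up to $n$ or more.

\subsection{Remarks on the Bound}
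\begin{itemize}
\item The bound is attained. The flat interval of length $\pi R$ has $m_n=n/R$ for all $n$. For a closed example, take the Klein bottle defined by $(y_1,y_2)\sim(y_1+2\pi R,y_2)\sim(-y_1,y_2+\pi r)$. Its modes independent of $y_2$ are $\cos(ny_1/R)$, and all others have mass at least $1/r$. So $m_n=n\,m_1$ for all $n\le R/r$. Products with small tori give closed Ricci-flat examples in every higher dimension.
\item On Klein's circle each non-zero mass occurs twice, so it is the orbifold $S^1/\mathbb Z_2$ of that circle which saturates (\ref{main}).
\item If no open subset of $Y$ is a Riemannian product with an interval, then $m_n<n\,m_1$ for every $n\ge2$.
\item With $W=0$ and $Y$ a smooth bounded convex Euclidean domain, the theorem gives $\mu_n\le n^2\mu_1$. It is shown in [11, Section 4] that any bound $\mu_n\le c\,\mu_1$ valid for all such domains of a given dimension holds for all bounded open convex sets of that dimension. The conjecture of [10] follows for every $n$.
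\end{itemize}

\section{Conclusion}
Among compactifications obeying (\ref{curv}) with a given lightest mass, the evenly spaced tower of a flat interval is the sparsest possible. Up to any scale $M$ there are at least $\lfloor M/m_1\rfloor$ massive gravitons, whatever the number and shape of the extra dimensions. Our proof needs a smooth internal space and the sign condition (\ref{curv}). It does not cover singular sources or general warping in more than five dimensions, for which we refer to the bounds of [8]. Nor does it control the gaps between neighbouring masses high in the tower. We do not know whether the stronger inequality (\ref{sub}) holds under (\ref{curv}) in all dimensions.

\end{document}
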